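# Spectral statistics of randomly signed expanders: local law and Tracy–Widom edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We put independent random signs on the edges of a deterministic $d$-regular expander on $N$ vertices, with $d\ge3$ fixed. If the girth is at least logarithmic in $N$, we prove a local Kesten–McKay law for the signed adjacency matrix and the complete delocalization of all its eigenvectors. If moreover a weighted density of cycles is $O(N^{-2/3})$, the extreme eigenvalues have the same limiting joint law as those of the GOE, with an explicit centering. As a consequence, for almost every $d$-regular graph and almost every nonbipartite Lubotzky–Phillips–Sarnak graph, at least 66% of all signings have norm below $2\sqrt{d-1}$. This confirms the signing conjecture of Bilu and Linial for these graphs.

## 1. Introduction

Wigner's universality hypothesis predicts that the local eigenvalue statistics of a large disordered system depend only on its symmetry class. It is natural to ask how sparse a matrix may be, and how little randomness it may carry, before this prediction fails. For Erdős–Rényi graphs, Erdős, Knowles, Yau and Yin proved a local semicircle law and eigenvector delocalization at polylogarithmic degree [EKYY1], and universality at degree $\gg N^{2/3}$ [EKYY2]. The local law was later extended to degree $C\log N$ [HKM], bulk universality to degree $(\log N)^{2+\epsilon}$ [HK], and edge universality, up to a random shift, to degree $N^\epsilon$ [HY2]. Below a logarithmic threshold, vertices of large degree make the edge statistics Poissonian [ADK].

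Bounded degrees become accessible when the graph is regular. For the uniformly random $d$-regular graph, the local law was proved in [BHY, HY1], edge universality by Huang, McKenzie and Yau [HMY], and bulk universality in [OAI, HHW]; see [HX] for random lifts. In these models the graph itself is random, so that the neighbours of a vertex can be resampled from the whole vertex set. The random Schrödinger operators that motivate the subject are different: their geometry is fixed, and only their coefficients are random.

In this paper we prove edge universality for a matrix of the latter kind. The graph is deterministic and has bounded degree, and the disorder is one fair sign per edge. The Tracy–Widom law for signed regular graphs was obtained by Sodin [So] for polynomially large degree. At fixed degree, the closest result we know is that of Mohanty, O'Donnell and Paredes [MOP], which for logarithmic girth gives the bound $2\sqrt{d-1}+(\log N)^{-2+o(1)}$ on the norm. We determine the fluctuations, which are of order $N^{-2/3}$.

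The model also has a combinatorial origin. A signing encodes a 2-lift of the graph, and the new eigenvalues of the lift are those of the signed matrix. Bilu and Linial [BL] conjectured that every $d$-regular graph has a signing of norm at most $2\sqrt{d-1}$. Marcus, Spielman and Srivastava [MSS] proved the one-sided version, and hence the bipartite case. For the nonbipartite graphs covered here, we show that a majority of all signings satisfy the two-sided bound.

The proof uses a nonbacktracking Green function, for which flipping a sign is a small perturbation although the matrix entries are of order one. Its squared entries diffuse along the nonbacktracking random walk, and the mixing of this walk replaces the averaging usually supplied by a random geometry. An inequality expressing this diffusion gives the local law. The corresponding identity in expectation gives the microscopic loop equations, which characterize the limit by a theorem of Bourgade and Huang [BH].

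Several ideas are borrowed. The combination of large deviations, a self-consistent equation and a continuity argument follows [EKYY1]. The use of randomness on the boundary of a ball comes from [BHY, HY1], diffusion equations for squared Green function entries from [EKYY3], and edge loop equations for graphs from [HMY, BH]. Shifts of the edge caused by loops appear for band matrices in [LZ].

## 2. Definitions and results

Fix $d\ge3$ and set $q:=d-1$. Let $\mathbb G\equiv\mathbb G_N$ be a deterministic simple $d$-regular graph on $N$ vertices. Its edges carry independent signs $\sigma_{ij}=\sigma_{ji}$, uniform in $\{\pm1\}$. The matrix $A$ has entries $\sigma_{ij}$ on the edges and $0$ elsewhere, and eigenvalues $\lambda_1\ge\dots\ge\lambda_N$. For a fixed $\gamma>0$ we consider two conditions.

- **(E)** Apart from one copy of $d$, the eigenvalues of the unsigned adjacency matrix lie in $[-d+\gamma,d-\gamma]$.
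- **(G)** The girth of $\mathbb G$ is at least $\gamma\log N$.

Constants $c,C>0$ may depend on all fixed parameters. We write $X\prec Y$ if $|X|\le N^{o(1)}Y$, with a deterministic $o(1)$ that is uniform in all indices and spectral parameters.

**Definition 2.1.** Let $L:=\lceil(\log N)^2\rceil$ and
$$U_{ij}:=\sum_{n=0}^Lq^{-n}\,\#\{\text{nonbacktracking walks of length $n$ from $i$ to $j$}\}.$$
For an edge $f$, define $U^{(f)}$ in the same way in $\mathbb G\setminus f$. The *cycle density* $\xi$ is the average of $U^{(f)}_{ij}$ over all edges $f=\{i,j\}$.

For $z=E+\mathrm i\eta\notin\mathbb R$, let $u=u(z)$ solve $z=1/u+qu$ with $|u|<q^{-1/2}$. The Stieltjes transform of the Kesten–McKay law is $m_d:=-u/(1-u^2)$. Set
$$G:=(A-z)^{-1},\qquad m:=\frac1N\operatorname{Tr}G,\qquad\Phi:=\frac1N\Big(1+\frac{\operatorname{Im}m}{\eta}\Big).$$

**Theorem 2.2 (Local law and delocalization).** *Assume (E) and (G), and fix $a\in(0,1)$. With probability at least $1-e^{-c(\log N)^2}$, for all $z$ in $\mathbf D:=\{|E|\le2d,\ N^{-1+a}\le\eta\le4q\}$ and all $i,j$,*
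$$|G_{ii}-m_d|\le N^{-c},\qquad|G_{ij}|^2\prec U_{ij}+\Phi .$$
*On the same event, every normalized eigenvector satisfies $\|\mathbf v\|_\infty^2\le CN^{-1+a}$.*

The scale of the edge is
$$\eta_*:=(\mathcal AN)^{-2/3},\qquad\mathcal A:=\frac{d\,q^{1/4}}{(d-2)^2}.$$
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, the edge limit of the GOE. The law $F_1$ of $\mathfrak a_1$ is the Tracy–Widom distribution.

**Theorem 2.3 (Edge universality).** *Assume (E), (G) and $\xi=O(N^{-2/3})$. For every fixed $k$,*
$$\eta_*^{-1}\Big(\lambda_j-2\sqrt q-(d-2)^2q^{-3/2}\,\xi\Big)_{j\le k}\ \longrightarrow\ (\mathfrak a_j)_{j\le k}$$
*in distribution. The same holds for $(-\lambda_{N+1-j})_{j\le k}$.*

A few short cycles can be tolerated. Let $\Xi:=\sum_{n=1}^{L+1}q^{-n}c_n$, where $c_n$ counts the closed nonbacktracking walks of length $n$ that do not backtrack at their base point either. Note that $\xi\le\Xi/N$.

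**Theorem 2.4 (Graphs with short cycles).** *Assume (E), that every ball of radius $\gamma\log N$ contains at most one cycle, and that $\Xi\prec1$. Then the conclusion of Theorem 2.3 holds with $\xi$ replaced by $0$.*

**Corollary 2.5 (Ramanujan signings).** *Under the assumptions of Theorem 2.4, or those of Theorem 2.3 with $\xi=o(N^{-2/3})$,*
$$\liminf_{N\to\infty}\mathbb P\big(\|A\|<2\sqrt{d-1}\big)\ \ge\ 2F_1(0)-1\ >\ 0.66 .$$
*This applies to the following graphs:*

1. *a proportion $1-o(1)$ of all $d$-regular graphs on $N$ vertices;*
2. *the nonbipartite Ramanujan graphs $X^{p,\mathsf n}$ of [LPS], with $p=d-1$ fixed, for all admissible primes $\mathsf n$ outside a set having $O(Q^{1/2}(\log Q)^2)$ elements below $Q$.*

In particular, most 2-lifts of the graphs in 2 are again Ramanujan.

**Remark 2.6.** The order $N^{-2/3}$ for $\xi$ is the true threshold. If $N^{2/3}\xi$ has a positive limit, Theorem 2.3 shows that the edge is displaced outward on the scale of its fluctuations. We make no claim about the conjecture of [BL] for arbitrary graphs.

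## 3. Preliminaries

In Sections 3–6 we assume (E) and (G).

### 3.1. Nonbacktracking walks

The letters $x,y,b,f$ denote the $M:=dN$ directed edges. The edge $x$ runs from $x_-$ to $x_+$, and $\bar x$ is its reversal. Write $x\to y$ if $x_+=y_-$ and $y\ne\bar x$. A *path* with $n$ steps is a sequence $x_0\to\dots\to x_n$. For a vector $v$ indexed by directed edges, $\langle v\rangle$ is its average and $\|v\|_2:=\langle|v|^2\rangle^{1/2}$.

Let $P_{xy}:=q^{-1}\mathbf 1(x\to y)$, which is doubly stochastic, and let $\Pi_{xy}:=1/M$. By [LP, Proposition 3.1], $qP$ is unitarily equivalent to a direct sum of the trivial block $q$, blocks $\pm1$, and bounded triangular $2\times2$ blocks. The eigenvalues of the latter solve $\nu^2-\lambda\nu+q=0$, with $\lambda$ a nontrivial eigenvalue of $\mathbb G$. Hence (E) gives
$$\|P^n-\Pi\|\le C\rho^n\qquad\text{for some constant }\rho<1.\tag{3.1}$$
Set $r:=\lfloor\gamma\log N/10\rfloor$. By (G), two distinct nonbacktracking walks with the same endpoints have total length at least $10r$. In particular,
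$$\max_{x,y}(P^n)_{xy}\le q^{-\min(n,r)}.\tag{3.2}$$

Let $P_f$ be $P$ with the columns $f,\bar f$ set to zero, and let $\operatorname{dist}_f$ be the distance in $\mathbb G\setminus f$. We allow $f=\emptyset$, meaning that no edge is removed. Abbreviate $U^{(f)}_{xy}:=U^{(f)}_{x_+y_+}$. Then $(P_f^n)_{xy}\le U^{(f)}_{xy}$ for $n\le L$, and $\xi=\langle U^{(f)}_{f\bar f}\rangle$.

**Lemma 3.1.** *The row sums of $U^{(f)}$ are $\prec1$. Moreover, entrywise,*
$$U^{(f)}_{ij}\prec q^{-\min(r,\operatorname{dist}_f(i,j))},\qquad U^{(f)}U^{(f)}\prec U^{(f)}+N^{-1}.$$

*Proof.* The first claim is clear, and the second follows from (3.2). For the third, concatenate two nonbacktracking walks and erase the backtracking at the junction. Given the resulting walk, of length $n\le2L$, there are at most $(n+1)Cq^k$ preimages whose erased segment has length $k$, each of weight $q^{-n-2k}$. The sum over $k$ converges. By (3.1), the lengths $n>L$ contribute $\prec N^{-1}$. ∎

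In particular, $U^{(f)}_{ij}+N^{-1}$ changes by at most a factor $N^{o(1)}$ when $i$ or $j$ moves to a neighbour in $\mathbb G\setminus f$.

### 3.2. The nonbacktracking Green function

We temporarily allow weights $\sigma_x=\sigma_{\bar x}\in\{0,\pm1\}$. Define
$$\Sigma_{xy}:=\sigma_x\mathbf 1(y=\bar x),\qquad\Gamma_{xy}:=\mathbf 1(x\to\bar y),\qquad K:=(\Gamma^{-1}-u\Sigma)^{-1}.$$
Here $\Gamma=TT^*-1$ with $T_{xi}:=\mathbf 1(x_+=i)$, and $K$ is symmetric. We have $T^*\Sigma T=A$, and $D:=T^*\Sigma^2T$ is the diagonal matrix counting the nonzero weights at each vertex. With $S:=(1+u\Sigma)^{-1}$, the Woodbury identity gives
$$K=m_d^{-1}\,ST\,\big(A-z+u(d-D)\big)^{-1}\,T^*S-S.\tag{3.3}$$
Since $\operatorname{Im}u$ and $\eta$ have opposite signs, the inverse has norm at most $1/|\eta|$. Thus $K$ exists for all weights, and $\|K\|\le C/\eta$ on $\mathbf D$. If no weight vanishes, the inverse is $G$, and the Ihara–Bass formula reads
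$$\det(1-u\Gamma\Sigma)=(1-u^2)^{M/2-N}u^N\det(z-A).\tag{3.4}$$
For any two systems of weights,
$$K_{xy}=\Gamma_{xy}+u\sum_{b:\,x\to b}\sigma_bK_{by},\qquad K'-K=uK(\Sigma'-\Sigma)K'=uK'(\Sigma'-\Sigma)K.\tag{3.5}$$

From now on $K$ refers to the random signs, and $K^{(f)}$ is obtained by setting $\sigma_f=0$. Then
$$K_{xy}=K^{(f)}_{xy}+u\sigma_f\big(K^{(f)}_{xf}K_{\bar fy}+K^{(f)}_{x\bar f}K_{fy}\big).\tag{3.6}$$
Set
$$\theta:=\sqrt q\,u,\quad\kappa:=\frac{d-2}{du},\quad\alpha_x:=K_{xx},\quad\beta_x:=K_{x\bar x},\quad\mu_x:=|\alpha_x|+|\alpha_{\bar x}|+|\beta_x|.$$
Note that $|\theta|<1$.

**Lemma 3.2 (Identities).** *We have*
$$\langle\alpha\rangle=-\kappa(m-m_d),\qquad G_{x_+y_+}=m_d\big(S^{-1}KS^{-1}+S^{-1}\big)_{xy},\tag{3.7}$$
$$\alpha=\theta^2P\alpha+\zeta,\qquad\zeta_x:=u^2\sum_{b\ne b':\,x\to b,\ x\to b'}\sigma_b\sigma_{b'}K_{bb'},\tag{3.8}$$
$$(1-\theta^2)\langle\alpha\rangle=(d-2)u\,\langle\sigma\beta\rangle.\tag{3.9}$$

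*Proof.* Both parts of (3.7) follow from (3.3). For the first, take the trace and use $T^*S^2T=(d(1+u^2)-2uA)/(1-u^2)^2$ and $AG=1+zG$. Applying the recursion in (3.5) to both indices of $K_{xx}$ gives (3.8).

Let $Z$ be the sum of $\sigma_b\sigma_{b'}K_{bb'}$ over ordered pairs $b\ne b'$ with a common tail. Then $\sum_x\zeta_x=(d-2)u^2Z$, while (3.5) gives $\sum_x\sigma_x\beta_x=uZ$. Averaging (3.8) now proves (3.9). ∎

By (3.8), $\alpha-\langle\alpha\rangle=\sum_{n\ge0}\theta^{2n}(P^n-\Pi)\zeta$. Hence (3.1) implies
$$\|\alpha-\langle\alpha\rangle\|_2\le C\|\zeta\|_2,\qquad\|\alpha-\langle\alpha\rangle\|_\infty\le C\log N\,\|\zeta\|_\infty.\tag{3.10}$$
From (3.3) and $\sum_{i,j}|G_{ij}|^2=N\operatorname{Im}m/\eta$ we get
$$M^{-2}\sum_{x,y}|K_{xy}|^2\le C\Phi.\tag{3.11}$$

### 3.3. The control parameter

Call the pair $(x,y)$ *$n$-facing* if some path with between $1$ and $n$ steps leads from $x$ to $\bar y$. This relation is symmetric. Define
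$$\Lambda:=\max\{|K_{xy}|:(x,y)\text{ is not $r$-facing}\},\qquad\Upsilon:=\max_y\sum_x|K_{xy}|^2.$$
In particular $\mu_x\le3\Lambda$.

**Lemma 3.3.** *If $\Lambda$ is smaller than a small constant, the following hold.*

(i) *If a path with $n\in[1,r]$ steps leads from $x$ to $\bar y$, then $|K_{xy}|\le|u|^{n-1}+C\Lambda$. Hence all entries of $K$ and $G$ are bounded.*

(ii) *The entries of $K^{(f)}$ are bounded, and they are $O(\Lambda)$ on pairs that are not $2r$-facing. Its columns have squared norm at most $C\Upsilon$.*

(iii) *We have $|K^{(f)}_{ff}|\le2|\alpha_f|$ and*
$$\sigma_f\beta_f=\sigma_fK^{(f)}_{f\bar f}+u(\alpha_f\alpha_{\bar f}+\beta_f^2)+O(\mu_f^3).\tag{3.12}$$

*Proof.* For (i), use induction on $n$ in the recursion (3.5). Only a successor of $x$ lying on the path can form an $r$-facing pair with $y$.

The $2\times2$ block of $K$ on $\{f,\bar f\}$ is $O(\mu_f)$, so the Neumann series for $K^{(f)}$ converges and gives
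$$K^{(f)}_{xy}=K_{xy}-u\sigma_f(K_{xf}K_{\bar fy}+K_{x\bar f}K_{fy})+O(\Lambda)\big(|K_{xf}|+|K_{x\bar f}|\big)\big(|K_{fy}|+|K_{\bar fy}|\big).$$
If $(x,f)$ and $(\bar f,y)$ are both $r$-facing, then $(x,y)$ is $2r$-facing; the same holds with $f$ and $\bar f$ exchanged. This proves (ii). The same expansion for $x,y\in\{f,\bar f\}$, together with (3.6), gives (iii). ∎

## 4. The local law: proof of Theorem 2.2

### 4.1. Basic estimates on the event $\Omega$

Let $\ell:=\lceil\sqrt{\log N}\rceil$, so that $q^\ell\prec1$. Given $f$ and $x$, let $\partial$ be the set of last edges of the paths $x\to x_1\to\dots\to x_\ell$ with all $x_i\notin\{f,\bar f\}$. For $b\in\partial$ this path is unique. Let $\epsilon_b:=\sigma_{x_1}\cdots\sigma_{x_\ell}$, and let $K^\circ$ be $K^{(f)}$ with the weights on $\partial$ also set to zero.

Conditionally on the signs outside $\partial$, the matrix $K^\circ$ is fixed and the $\epsilon_b$ are independent uniform signs. Let $\Omega$ be the event that
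$$\Big|\sum_{b\in\partial}\epsilon_bK^\circ_{by}\Big|\le\log N\Big(\sum_{b\in\partial}|K^\circ_{by}|^2\Big)^{1/2}+N^{-2}\tag{4.1}$$
for all $f,x,y$ and all $z\in\mathbf D$. By (3.3), $K^\circ$ is Lipschitz in $z$ with constant $N^C$. Hoeffding's inequality on a fine lattice therefore gives $\mathbb P(\Omega^c)\le e^{-c(\log N)^2}$. The rest of this section is deterministic.

**Lemma 4.1.** *Let $\Lambda_0$ be a fixed negative power of $N$. On $\Omega$, for every $z\in\mathbf D$ with $\Lambda\le\Lambda_0$,*
$$|K^{(f)}_{xy}|^2\prec U^{(f)}_{xy}+\Phi,\qquad\Upsilon\prec N\Phi.\tag{4.2}$$

*Proof.* Fix $f$. For $b,b'\in\partial$, neither $(b,b')$ nor $(b,\bar b')$ is $2r$-facing, so the corresponding entries of $K^{(f)}$ are $O(\Lambda_0)$. By (3.5),
$$K^{(f)}_{by}-K^\circ_{by}=u\sum_{b'\in\partial}\sigma_{b'}\big(K^\circ_{bb'}K^{(f)}_{\bar b'y}+K^\circ_{b\bar b'}K^{(f)}_{b'y}\big).\tag{4.3}$$
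Let $X_1:=\max|K^\circ_{bb'}|$ and $X_2:=\max|K^\circ_{b\bar b'}|$. Choosing $y\in\partial$, and then $\bar y\in\partial$, gives
$$X_1\le C\Lambda_0+Cq^\ell\Lambda_0(X_1+X_2),\qquad X_2\le C\Lambda_0+Cq^\ell(X_1+\Lambda_0X_2).$$
Hence $X_1+X_2\prec\Lambda_0$.

Now fix any $y$. Set $\psi_x:=|K^{(f)}_{xy}|^2$ and $\mathcal N_{xx'}:=\mathbf 1(\operatorname{dist}_f(x_+,x'_+)\le\ell)$. Iterating (3.5) $\ell$ times gives
$$K^{(f)}_{xy}=O(\mathcal N_{xy})+u^\ell\sum_{b\in\partial}\epsilon_bK^{(f)}_{by}.$$
Use (4.3) to pass to $K^\circ$, apply (4.1), and use (4.3) again to pass back. Since $|u|^{2\ell}\le q^{-\ell}$, we obtain the diffusion inequality
$$\psi\le C\mathcal N_{\cdot\,y}+N^{-3}+\big(C(\log N)^2P_f^\ell+\Lambda_0\mathcal N\big)\psi.\tag{4.4}$$

Iterate (4.4) $n_0:=\lceil C_0\log N/\ell\rceil$ times, and expand the powers of the bracket into words in the letters $P_f^\ell$ and $\Lambda_0\mathcal N$. The number of words and their prefactors are $\exp O(n_0\log\log N)\prec1$. The constant term $N^{-3}$ contributes $\prec N^{-3}$.

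The row and column sums of $\mathcal N$ are $\prec1$, and $\psi\le C$. Hence there is a constant $k_0$, independent of $C_0$, such that the words with at least $k_0$ letters $\Lambda_0\mathcal N$ contribute $O(N^{-2})$. The other words are of two kinds.

- A word applied to $\mathcal N_{\cdot\,y}$ gives a product of boundedly many kernels, each $\prec U^{(f)}$. By Lemma 3.1 it contributes $\prec U^{(f)}_{xy}+N^{-1}$.
- A word of length $n_0$ applied to $\psi$ contains a factor $P_f^n$ with $n\ge C_0\log N/(2k_0)$. For large $C_0$, the entries of this factor are at most $2/M$ by (3.1). The other factors have row and column sums $\prec1$, so the word contributes $\prec\langle\psi\rangle$.

We conclude that
$$|K^{(f)}_{xy}|^2\prec U^{(f)}_{xy}+N^{-1}+N^{-1}\sum_{x'}|K^{(f)}_{x'y}|^2.$$
Take $f=\emptyset$, sum over $y$, and use (3.11) and the symmetry of $K$. This gives $\Upsilon\prec N\Phi$. The first bound in (4.2) then follows from Lemma 3.3(ii). ∎

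### 4.2. The self-consistent equation

Set $\varepsilon:=N^{-\min(\gamma,a)/100}$ and $\Lambda_0:=\varepsilon^{1/4}$.

**Lemma 4.2.** *On $\Omega$, if $z\in\mathbf D$ and $\Lambda\le\Lambda_0$, then*
$$\Lambda\prec\varepsilon+|\langle\alpha\rangle|,\qquad(1-\theta^2)\langle\alpha\rangle-(d-2)u^2\langle\alpha\rangle^2\prec\varepsilon+|\langle\alpha\rangle|^3.$$

*Proof.* Since $m$ is bounded, $\Phi\le CN^{-a}$. Lemmas 3.1 and 4.1 therefore give
$$|K^{(f)}_{xy}|\le\varepsilon\qquad\text{if }\operatorname{dist}_f(x_+,y_+)\ge r-1.\tag{4.5}$$
This includes $K^{(f)}_{f\bar f}$.

Suppose that $(x,y)$ is not $r$-facing, that $x\ne y$, and that $\operatorname{dist}(x_+,y_+)\le r-2$. After exchanging $x$ and $y$ if necessary, the geodesic from $x_+$ to $y_+$ starts with $\bar x$. Then $\operatorname{dist}_x(x_+,y_+)\ge r$. By (3.6) with $f=x$, (4.5) and Lemma 3.3(iii),
$$|K_{xy}|\le C\varepsilon+2|\alpha_x|\,|K_{\bar xy}|.\tag{4.6}$$
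Together with (4.5), this shows $\Lambda\le C(\varepsilon+\|\alpha\|_\infty)$.

For distinct $b,b'$ with a common tail, $(\bar b,b')$ is not $r$-facing. So (4.6) gives $\|\zeta\|_\infty\le C(\varepsilon+\Lambda^2)$, and (3.10) gives $\|\alpha-\langle\alpha\rangle\|_\infty\prec\varepsilon+\Lambda^2$. As $\Lambda\le\Lambda_0$, the first claim follows.

By (3.12) and (4.5), $|\beta_f|\le C(\varepsilon+\Lambda^2)$, and therefore $\sigma_f\beta_f-u\langle\alpha\rangle^2\prec\varepsilon+\Lambda^3$. Insert this into (3.9). ∎

### 4.3. Continuity argument

Fix $E$ and decrease $\eta$ from $4q$. At $\eta=4q$ we have $q|u|\le1/2$, and iterating (3.5) gives $\Lambda\le2^{1-r}<\delta:=\varepsilon^{1/3}$. As long as $\Lambda\le\Lambda_0$, Lemma 4.2 gives
$$\big|(1-\theta^2)\langle\alpha\rangle-(d-2)u^2(1+o(1))\langle\alpha\rangle^2\big|\le\delta^2.$$

The quantity $|1-\theta^2|$ is comparable to $|z^2-4q|^{1/2}$, which decreases as $\eta$ decreases. While $|z^2-4q|^{1/2}\ge C_1\delta$, with $C_1$ large, the display excludes $|\langle\alpha\rangle|=\delta$. By continuity, $|\langle\alpha\rangle|<\delta$ in this range. Afterwards, the display gives $|\langle\alpha\rangle|\le C\delta$ directly. In both cases $\Lambda\prec\delta$, so $\Lambda$ never reaches $\Lambda_0$.

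Thus, on $\Omega$,
$$\Lambda\le N^{-c}\quad\text{and (4.2) hold for all }z\in\mathbf D.\tag{4.7}$$
The bounds on $G$ in Theorem 2.2 follow from (3.7). Finally, an eigenvector with eigenvalue $\lambda$ satisfies $|\mathbf v(i)|^2\le\eta\operatorname{Im}G_{ii}(\lambda+\mathrm i\eta)$, and we choose $\eta=N^{-1+a}$. ∎

## 5. The loop equations

From now on $a=1/4$ and $\xi=O(N^{-2/3})$. Write $z=2\sqrt q+\eta_*w$ and define
$$s(w):=N\eta_*\big(m(z)-m_d(2\sqrt q)\big),\qquad s_d(w):=N\eta_*\big(m_d(z)-m_d(2\sqrt q)\big),\qquad h:=s-s_d.$$
Then $s(w)$ is a real constant plus $\sum_j(\eta_*^{-1}(\lambda_j-2\sqrt q)-w)^{-1}$.

Fix a compact set $\mathbf K\subset\mathbb C\setminus\mathbb R$. All spectral parameters $w$ will lie in $t+\mathbf K$, where
$$0\le t\le t_*:=\lceil(d-2\sqrt q)/\eta_*\rceil.$$
The estimates are uniform in $t$. We enlarge $\mathbf K$ without comment when using Cauchy's formula. Set $Y:=1+|h(t+\mathrm i)|$.

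For a Nevanlinna function $g$, the integral representation gives $|g(w)-g(t+\mathrm i)|\le C\operatorname{Im}g(t+\mathrm i)$ on $t+\mathbf K$. Also $\operatorname{Im}s_d(t+\mathrm i)\le C(1+t)^{-1/2}$. It follows that
$$1+|h(w)|\asymp Y,\qquad|\langle\alpha\rangle|\le CN^{-1/3}Y,\qquad\Phi\le CN^{-2/3}Y.\tag{5.1}$$

A superscript $b$ indicates that $\sigma_b$ has been flipped. For any random variable $X$,
$$\mathbb E[\sigma_bX]=\tfrac12\mathbb E[\sigma_b(X-X^b)].\tag{5.2}$$
All our quantities are polynomially bounded in $N$, so we may work on the event that $\sigma$ and all its single flips lie in $\Omega$. There, (3.5), (3.7) and (4.7) give
$$Y\le N^{1/3-c},\qquad|h-h^b|\le CN^{-2/3}(\Upsilon+\Upsilon^b)\prec N^{-1/3}(Y+Y^b).\tag{5.3}$$
In particular $Y^b\asymp Y$.

A *weight* is a random variable $W\in[N^{-C},N^C]$ with $W^b\asymp W$ on this event. A polynomially bounded $F$ is *admissible* if $|F|\le CW$ and $|F-F^b|\le N^{-c}W$ on this event. We write $\approx$ for equality up to $O(N^{-2/3-c}\,\mathbb E[WY^2])$.

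**Lemma 5.1.** *Let $Z_n^2:=\big\langle\sum_b(P^n)_{fb}|K_{b\bar f}|^2\big\rangle$, where the average is over $f$. On $\Omega$, for $0\le n\le r$,*
$$\|\mu\|_2+Z_n\prec N^{-1/3}Y.$$

*Proof.* If $(P^n)_{fb}>0$, then $(b,f)$ is not $2r$-facing. So (3.6) gives $|K_{b\bar f}|\le2|K^{(f)}_{b\bar f}|+N^{-c}|\alpha_{\bar f}|$. The $f$-th rows of $P^n$ and $P_f^n$ coincide. By (4.2) and Lemma 3.1,
$$Z_n\prec(\xi+\Phi)^{1/2}+N^{-c}\|\alpha\|_2.$$
Moreover, $\|\beta\|_2=Z_0$, and $\|\alpha\|_2\le|\langle\alpha\rangle|+CZ_1$ by (3.10). The claim follows from (5.1). ∎

A tilde indicates evaluation at a second parameter $\tilde w$. Let $\nu_n(f)$ be the number of nonbacktracking walks of length $n$ from $f_+$ to $f_-$ in $\mathbb G\setminus f$. Define
$$\Theta(w,\tilde w):=\sum_{n=0}^L(u\tilde u)^n\langle\nu_n\rangle+(\theta\tilde\theta)^{L+1}M^{-2}\operatorname{Tr}K\tilde K.$$
By (3.11) and (5.1),
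$$|\Theta|\le CN^{-2/3}Y.\tag{5.4}$$

**Lemma 5.2 (Off-diagonal entries).** *For admissible $F$, we have $\mathbb E\,F\langle\beta\tilde\beta\rangle\approx\mathbb E\,F\,\Theta(w,\tilde w)$.*

*Proof.* Fix $f$ and set $k_x:=K^{(f)}_{x\bar f}$. By (3.12) and Lemma 5.1 we may replace $\beta_f\tilde\beta_f$ by $k_f\tilde k_f$. Multiplying the recursions (3.5) for $k_x$ and $\tilde k_x$ gives
$$k_x\tilde k_x=\mathbf 1(x\to f)+\theta\tilde\theta\,\big(P_f(k\tilde k)\big)_x+R_x,\tag{5.5}$$
where
$$R_x=u\tilde u\sum_{b\ne b'}\sigma_b\sigma_{b'}k_b\tilde k_{b'}+\mathbf 1(x\to f)\sum_b\sigma_b(uk_b+\tilde u\tilde k_b).$$
Here $b,b'$ range over the successors of $x$ other than $f,\bar f$.

For any two such successors, equal or not, (3.5) gives
$$k_{b'}-k^b_{b'}=2u\sigma_b\big(K^{(f)}_{b'b}\,k^b_{\bar b}+K^{(f)}_{b'\bar b}\,k^b_b\big).$$
The two entries of $K^{(f)}$ are $O(N^{-c})$ by Lemma 3.3(ii). By (4.2) and Lemma 3.1, all the entries of $k$ and $k^b$ that occur have squares $\prec U^{(f)}_{x\bar f}+N^{-2/3}Y$. Also, $U^{(f)}_{x\bar f}\ge1$ if $x\to f$. Applying (5.2) to each term of $R_x$, we find
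$$|\mathbb E\,FR_x|\le N^{-c}\,\mathbb E\,W\big(U^{(f)}_{x\bar f}+N^{-2/3}Y\big).$$

Iterate (5.5) $L+1$ times, starting from $x=f$, and average over $f$. By Lemma 3.1, the terms $R$ contribute at most $N^{-c}\,\mathbb E\,W(\xi+N^{-2/3}Y)\approx0$. The terms $\mathbf 1(x\to f)$ produce the first sum in $\Theta$.

It remains to treat $(P_f^{L+1}(k\tilde k))_f$. The $f$-th row of $P^{L+1}-P_f^{L+1}$ is nonnegative. Its entries are at most $2/M$ by (3.1), and its total mass is at most
$$\sum_{n=1}^{L+1}\big((P^n)_{ff}+(P^n)_{f\bar f}\big)\le N^{-c}$$
by (3.2). Using (4.2) and (3.1), we get
$$(P_f^{L+1}(k\tilde k))_f-\langle k\tilde k\rangle\prec N^{-1}+N^{-c}N^{-2/3}Y.$$
Finally, (3.5) shows that $k=K_{\cdot\bar f}+O(\Lambda)K_{\cdot f}+O(\Lambda)K_{\cdot\bar f}$. Thus $\langle k\tilde k\rangle=M^{-1}(K\tilde K)_{\bar f\bar f}+O(N^{-2/3-c}Y)$. Averaging over $f$ gives the second term of $\Theta$. ∎

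**Lemma 5.3 (Diagonal entries).** *For admissible $F$, we have $\mathbb E\,F\langle\alpha_f\alpha_{\bar f}\rangle\approx\theta^{2r}\,\mathbb E\,F\langle\alpha\rangle^2$.*

*Proof.* By (3.8), $\alpha=\theta^{2r}P^r\alpha+\sum_{n<r}\theta^{2n}P^n\zeta$. By (3.1),
$$\langle(P^r\alpha)_f\,\alpha_{\bar f}\rangle=\langle\alpha\rangle^2+O(N^{-c}\|\alpha\|_2^2).$$
The other terms are combinations of $\mathbb E\,F\sigma_b\sigma_{b'}K_{bb'}\alpha_{\bar f}$, where $b\neq b'$ have a common tail and lie $n+1\le r$ steps ahead of $f$. By (3.5),
$$K_{bb'}-K^b_{bb'}=2u\sigma_b\big(\alpha_bK^b_{\bar bb'}+\beta_bK^b_{bb'}\big),$$
$$\alpha_{\bar f}-\alpha^b_{\bar f}=2u\sigma_b\big(K_{b\bar f}K^b_{\bar b\bar f}+K_{\bar b\bar f}K^b_{b\bar f}\big).$$
None of the pairs $(\bar b,b')$, $(b,b')$, $(\bar b,\bar f)$ is $r$-facing, so the corresponding entries are $O(N^{-c})$. By (5.2), each term is therefore bounded by
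$$N^{-c}\,\mathbb E\,W\big(|K_{bb'}|^2+\mu_b^2+|\alpha_{\bar f}|^2+|K_{b\bar f}|^2\big).$$
Here we removed the flips by the change of variables $\sigma\mapsto\sigma^b$. Summing against $P^n$ and averaging over $f$ gives $N^{-c}\,\mathbb E\,W(Z_1^2+\|\mu\|_2^2+Z_{n+1}^2)$. By Lemma 5.1, the sum over $n<r$ is $\approx0$. ∎

**Proposition 5.4 (Loop equation).** *Let $F=\phi(h(w_2),\dots,h(w_p))$. Suppose that $\phi$ is holomorphic near the segments joining this argument to its single flips, and that its derivatives of order at most two are bounded there by $CW$. Suppose also that $\phi$ and its gradient are polynomially bounded at this argument. Then*
$$\frac{1-\theta^2}{(d-2)u^2}\,\mathbb E\,F\langle\alpha\rangle\approx\mathbb E\,F\big(\theta^{2r}\langle\alpha\rangle^2+\Theta(w,w)\big)+\frac2u\sum_{j}\mathbb E\,\partial_j\phi\;\partial_{\tilde w}\big(\tilde u\,\Theta(w,\tilde w)\big)\Big|_{\tilde w=w_j}.\tag{5.6}$$

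*Proof.* By (5.3), $F$ and $\partial_j\phi$ are admissible. The entry $k_f=K^{(f)}_{f\bar f}$ does not depend on $\sigma_f$. By (3.9), (3.12), (5.2) and Lemma 5.1, the left-hand side of (5.6) is
$$\approx\mathbb E\,F\langle\alpha_f\alpha_{\bar f}+\beta_f^2\rangle+\frac1{2u}\,\mathbb E\,\langle\sigma_fk_f(F-F^f)\rangle.$$
Lemmas 5.2 and 5.3 evaluate the first term.

For the second, (3.4) shows that a flip multiplies $\det(z-A)$ by $(1+2u\sigma_f\beta_f)^2-4u^2\alpha_f\alpha_{\bar f}$. The difference $h-h^f$ is the logarithmic $w$-derivative of this factor. Let $\hat\mu_f^2$ be the average of $\mu_f^2$ over small circles around the points $w_j$. Cauchy's formula gives, at these points,
$$h-h^f=4\sigma_f\,\partial_w(u\beta_f)+O(\hat\mu_f^2)=O(\hat\mu_f).$$
By Taylor expansion of $\phi$, and since $k_f=\beta_f+O(\mu_f^2)$,
$$\tfrac12\sigma_fk_f(F-F^f)=2\beta_f\sum_j\partial_j\phi\;\partial_w(u\beta_f)(w_j)+O\big(N^{-c}W(\mu_f^2+\hat\mu_f^2)\big).$$
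The error is negligible by Lemma 5.1. In the main term, write the derivative as a Cauchy integral and apply Lemma 5.2 with $\partial_j\phi$ in place of $F$. ∎

By (3.7), multiplying (5.6) by $(N\eta_*/\kappa)^2$ turns its left-hand side into $-\chi(w)\,\mathbb E\,Fh(w)$, where
$$\chi(w):=\frac{d\,(1-\theta^2)N\eta_*}{(d-2)^2u},\qquad|\chi(w)|\asymp(1+t)^{1/2}.\tag{5.7}$$

## 6. The extreme eigenvalues: proof of Theorem 2.3

Since $A$ and $-A$ have the same law, it suffices to treat the upper edge.

### 6.1. Convergence of the point process

We use the case $\beta=1$ of the following characterization.

**Theorem 6.1** (Bourgade and Huang [BH, Theorem 1.12]). *Let $s_N(w)$ be a real constant plus $\sum_j(x_j-w)^{-1}$, for a random finite family of real points $x_j$, and suppose that $s_N(w)$ has all moments. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\mathbb C\setminus\mathbb R$,*
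$$\mathbb E\Big[\big(s_N(w_1)^2+s_N'(w_1)-w_1\big)\prod_{j\ge2}s_N(w_j)+2\sum_{j\ge2}\partial_{w_j}\frac{s_N(w_1)-s_N(w_j)}{w_1-w_j}\prod_{l\ne1,j}s_N(w_l)\Big]$$
*is $o(1)\big(1+\mathbb E\max_j|s_N(w_j)|^{p+1}\big)$. Then $\sum_j\delta_{x_j}$ converges in distribution, for the vague topology, to the Airy$_1$ process.*

Take $t=0$. Then $\theta=1-q^{-1/4}\sqrt{\eta_*w}+O(N^{-2/3})$, and a direct calculation gives
$$s_d(w)=\sqrt w+O(N^{-1/3}),\qquad\chi(w)=2\sqrt w+O(N^{-1/3}).$$
All powers of $\theta$ and $\tilde\theta$ in (5.6) are $1+O(N^{-1/4})$. The first sum in $\Theta$ is therefore $\xi(1+O(N^{-1/4}))$.

For the second term of $\Theta$, note that
$$T^*S\tilde ST=\frac{d(1+u\tilde u)-(u+\tilde u)A}{(1-u^2)(1-\tilde u^2)}=q+O(N^{-1/3})+O(1)\,(A-z),$$
with scalar coefficients. Insert (3.3) and use $(A-z)G=1$. On $\Omega$ we obtain
$$M^{-2}\operatorname{Tr}K\tilde K=\kappa^2N^{-2}\operatorname{Tr}G\tilde G+O(N^{-1}Y).$$
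Since $\eta_*^2\operatorname{Tr}G\tilde G=(s(w)-s(\tilde w))/(w-\tilde w)$, this gives
$$\Big(\frac{N\eta_*}{\kappa}\Big)^2\Theta(w,\tilde w)=\tau+\frac{s(w)-s(\tilde w)}{w-\tilde w}+O(N^{-1/4}Y),\qquad\tau:=\frac{(d-2)^2q^{-3/2}\,\xi}{\eta_*}.$$
Here we used $N^2\eta_*^3=\mathcal A^{-2}$. By assumption, $\tau$ is bounded. By Cauchy's formula, the estimate may be differentiated in $\tilde w$.

Apply Proposition 5.4 with $w=w_1$, $F=\prod_{j\ge2}s(w_j)$ and $W=Y^{p-1}$. Since $h^2+\chi h=s^2-w+O(N^{-1/3}Y)$, we find
$$\mathbb E\Big[\big(s(w_1)^2+s'(w_1)-w_1+\tau\big)F+2\sum_{j\ge2}\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{l\ne1,j}s(w_l)\Big]=O\big(N^{-c}\,\mathbb EY^{p+1}\big).\tag{6.1}$$
By (5.1), $Y\le C(1+|s(w_1)|)$. Thus Theorem 6.1 applies to $s_N(w):=s(w+\tau)$. The points $\eta_*^{-1}(\lambda_j-2\sqrt q)-\tau$ converge vaguely to the Airy$_1$ process.

### 6.2. Absence of outliers

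To deduce the joint convergence of the largest points, we must show that $\eta_*^{-1}(\lambda_1-2\sqrt q)$ is bounded above in probability. Write $h_t:=h(t+\mathrm i)$, so that $\bar h_t=h(t-\mathrm i)$. Let $F$ be a function of $h_t,\bar h_t$ as in Proposition 5.4. Then (5.4), (5.6) and (5.7) give
$$(1+t)^{1/2}\,|\mathbb E\,Fh_t|\le C\,\mathbb E[WY^2].\tag{6.2}$$

First take $t=t_*$, $F=\bar h_t$ and $W=Y$. By (5.3),
$$N^{1/3}\,\mathbb E|h_t|^2\le CN^{1/3-c}\,(1+\mathbb E|h_t|^2).$$
Hence $h_{t_*}\to0$ in probability.

Next, for $1\le t\le t_*$, set $\delta:=t^{-1/10}$ and
$$F:=\frac{\bar h_t|h_t|^{18}}{(1+|h_t|^2)^{20}},\qquad W:=\frac{(|h_t|+\delta)^{17}}{Y^{38}},\qquad V:=Fh_t\ge0.$$
Since $\delta\ge cN^{-1/15}$, (5.3) shows that $W$ is a weight and that Proposition 5.4 applies. Distinguishing whether or not $|h_t|\in[\delta,1/\delta]$, we find $WY^2\le C\delta^{-3}V+C\delta^{17}$. As $\delta^{-3}=t^{3/10}$, (6.2) yields $\mathbb EV\le Ct^{-2}$ for all large $t$.

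By (5.1), there is a constant $C_2$ such that $|h_t|<1/4$ implies $|h_{t-1}|\le C_2$. The bound on $\mathbb EV$ gives
$$\mathbb P\big(1/4\le|h_t|\le C_2\big)\le Ct^{-2}.$$
Descend through the integers from $t_*$ to a large fixed $t_0$. With probability at least $1-C/t_0-o(1)$,
$$|h_t|<1/4\qquad\text{for all integers }t\in[t_0,t_*].\tag{6.3}$$

On this event $\operatorname{Im}s(t+\mathrm i)<1/2$ for these $t$. A pole of $s$ within distance $1$ of $t$ would give $\operatorname{Im}s(t+\mathrm i)\ge1/2$. Since also $\|A\|\le d$, we conclude that $\lambda_1\le2\sqrt q+t_0\eta_*$. This proves Theorem 2.3. ∎

## 7. Short cycles and Ramanujan signings

### 7.1. Proof of Theorem 2.4

We remove the short cycles by switchings and compare the two graphs. Decrease $\gamma$ so that $q^{\gamma\log N}\le N^{1/10}$. Set $R:=\lfloor\gamma\log N/10\rfloor$ and $g:=\lfloor R/10\rfloor$.

*Construction.* There are $n_1\le q^g\,\Xi\prec q^{R/10}$ cycles of length at most $g$, and their mutual distances are at least $9R$. Choose an edge $\{i_1,i_2\}$ on each of them. For each, choose a partner edge $\{j_1,j_2\}$ whose $R$-neighbourhood is a tree, so that all chosen edges are at mutual distance at least $9R$. This is possible because only $O(N^{1/5})$ edges are excluded at each choice.

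Replace each pair by $\{i_1,j_1\},\{i_2,j_2\}$, which inherit the two signs. Call the resulting $d$-regular graph $\mathbb G'$, and mark its quantities with a prime. A switching turns the union of the two $R$-neighbourhoods into a tree. Hence the balls of radius $R$ in $\mathbb G'$ around the switched vertices are trees, and $\mathbb G'$ has girth greater than $g$.

*The graph $\mathbb G'$ satisfies the assumptions of Theorem 2.3.* A closed walk that uses a new edge can be rotated to start there. So $\Xi'\le\Xi+CL^2n_1$, and $\xi'=o(N^{-2/3})$.

To check (E), let $\mathbf v\perp\mathbf 1$ be a normalized eigenvector of the unsigned graph $\mathbb G'$, with eigenvalue $|\lambda|\ge(d+2\sqrt q)/2$. Around a switched vertex $i$, the sums of $\mathbf v$ over spheres obey the three-term recursion of the tree. The sum at radius $R$ is therefore at least $c(\sqrt q+c)^R|\mathbf v(i)|$ in absolute value. By Cauchy–Schwarz, $\mathbf v(i)^2$ is at most $N^{-c}$ times the mass of $\mathbf v$ in that ball.

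Each vertex lies in at most four such balls, so the switched vertices carry mass $o(1)$. The Rayleigh quotient of $\mathbf v$ in $\mathbb G$ is thus $\lambda+o(1)$, and $|\lambda|\le d-\gamma+o(1)$. This proves (E) for $\mathbb G'$ with a smaller constant.

*Comparison.* Identify each directed edge with the half-edge at its head. The two graphs then have the same $\Gamma$, and $\Sigma-\Sigma'$ is supported on a set $\mathcal X$ of $4n_1$ half-edges. We claim that, on $\Omega'$ and for $w\in t+\mathbf K$,
$$\|K'_{\mathcal X\mathcal X}\|\le q^{-1}+o(1).$$
Within one switching, the only pair that can be facing consists of the half-edges at $i_1$ and $i_2$. Its path runs around the opened cycle and has at least three steps. So Lemma 3.3(i) bounds this entry by $q^{-1}+o(1)$, and the other entries are $o(1)$.

A walk between different switchings has length at least $9R$, and its first $R$ steps lie in a tree. Hence $U'\prec q^{-R}$ there. By (4.2), the corresponding entries of $K'$ are $\prec q^{-R/2}+N^{-1/6}$, and their row sums are $o(1)$. This proves the claim.

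Since $\|u(\Sigma-\Sigma')\|\le2q^{-1/2}$ and $2q^{-3/2}<3/4$, the Neumann series converges. It gives $K-K'=K'\mathcal VK'$, with $\mathcal V$ supported on $\mathcal X$ and $\|\mathcal V\|\le C$. The identity (3.7) does not use (G), so
$$|h-h'|\le CN^{-2/3}n_1\Upsilon'\le N^{-1/4}Y'.$$
By this bound and Cauchy's formula, the equations (6.1) for $\mathbb G'$ imply those for $\mathbb G$, with $\tau=o(1)$. Likewise, (6.3) for $\mathbb G'$ gives $|h_t|<1/3$ for $\mathbb G$, which suffices to exclude outliers. Theorem 2.4 follows. ∎

### 7.2. Proof of Corollary 2.5

Each of the events $\lambda_1<2\sqrt q$ and $\lambda_N>-2\sqrt q$ has limiting probability $F_1(0)=0.8319\ldots$. A union bound gives the inequality.

*Almost all regular graphs.* With probability $1-o(1)$, a uniformly random $d$-regular graph satisfies (E) by [F]. It also has at most one cycle in each ball of radius $\frac15\log_qN$, by [LS, Lemma 2.1].

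To bound $\Xi$, reveal the configuration model along a nonbacktracking random walk of length $n\le L+1$. Suppose that the walk is closed and does not backtrack at its base point. Then either a newly revealed edge hits the starting vertex, or newly revealed edges hit visited vertices at least twice. This has probability $O(n/N+n^4/N^2)$. Hence $\mathbb E\,\Xi=O(L^2)$, also after conditioning on simplicity. So $\Xi\le(\log N)^5$ with probability $1-o(1)$, and Theorem 2.4 applies.

*LPS graphs.* Let $p$ and $\mathsf n$ be distinct primes congruent to $1$ modulo $4$, with $p$ a square modulo $\mathsf n$. By [LPS], for large $\mathsf n$ the graph $X^{p,\mathsf n}$ is a nonbipartite $(p+1)$-regular Ramanujan graph with $N\asymp\mathsf n^3$ and girth $g\ge2\log_p\mathsf n$. The number of nonbacktracking walks of length $k\ge1$ from a vertex to itself is at most the number of integer solutions of
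$$p^k=x_0^2+4\mathsf n^2(x_1^2+x_2^2+x_3^2),\qquad(x_1,x_2,x_3)\ne0.\tag{7.1}$$

We count these solutions as in [DSV]. The integer $x_0$ lies in one of two classes modulo $\mathsf n^2$. An integer $j$ has at most $j^{1/2+o(1)}$ representations as a sum of three squares. For $k\le C\log N$, the number of solutions is thus $\prec(1+p^{k/2}/\mathsf n^2)\,p^{k/2}/\mathsf n$. Using (3.1) for larger $k$, we get
$$\xi\prec N^{-1}+p^{-g/2}/\mathsf n.$$
If $p^g\ge\mathsf n^{5/2}$, then $\xi\prec N^{-3/4}$, and Theorem 2.3 applies.

Otherwise, (7.1) gives $p^k=x_0^2+4j\mathsf n^2$ with $p^k<\mathsf n^{5/2}$ and $1\le j<\mathsf n^{1/2}$. For fixed $(k,j)$ this equation has at most $6(k+1)$ solutions $(x_0,\mathsf n)$, because $\mathbb Q(\sqrt{-j})$ has at most $k+1$ ideals of norm $p^k$ and at most six units. There are therefore $O(Q^{1/2}(\log Q)^2)$ exceptional primes $\mathsf n\le Q$. ∎
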